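\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\begin{center}\LARGE On Sylvester's problem in high dimensions\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The convex hull of $d+1$ uniform random points of a $d$-dimensional convex body is a random simplex. A conjecture going back to Blaschke says that, among bodies of given volume, its expected volume is largest for simplices. We prove this in all sufficiently high dimensions, and show that there are no other maximizers.
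\end{abstract}

\section{Introduction}

Let $K$ be a $d$-dimensional convex body, and let $V_K$ be the volume of the simplex spanned by $d+1$ independent uniform points of $K$. The probability that $d+2$ such points are in convex position is $1-(d+2)\,\E V_K/\vol K$. Sylvester's problem asks for the extreme values of this affine invariant. Blaschke~\cite{Bl} solved it in the plane, and Groemer~\cite{Gr} showed that ellipsoids minimize $\E V_K/\vol K$ in every dimension. For the maximum, the conjecture is that
\begin{equation}\label{conj}
\frac{\E V_K}{\vol K}\le \frac{\E V_T}{\vol T},\qquad T\text{ a simplex.}
\end{equation}
It holds for polytopes with $d+2$ vertices~\cite{DL}, and some classes of bodies are known not to contain a maximizer~\cite{CCG}. To our knowledge, \eqref{conj} has not been proved in any dimension $d\ge3$.

Up to a factor $C^d$, inequality \eqref{conj} is equivalent to the slicing problem. This connection motivated Meckes' question whether $\E V_K$ is monotone under inclusion. Rademacher~\cite{Ra}, Reichenwallner and Reitzner~\cite{RR}, and Kunis, Reichenwallner and Reitzner~\cite{KRR} showed that $\E V_K$ and its higher moments are in general not monotone. The slicing problem was later solved by Klartag and Lehec~\cite{KL}. A recent preprint proves its sharp form, which is the analogue of \eqref{conj} for the second moment.

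\begin{theorem}[OpenAI~\cite{OAI}]\label{second}
For every convex body, $\E V_K^2/(\vol K)^2\le\E V_T^2/(\vol T)^2$. Every log-concave random vector in $\R^m$ with covariance matrix $\Sigma$ has entropy at least $m+\frac12\log\det\Sigma$.
\end{theorem}

The second moment depends only on the covariance matrix of $K$, but the first moment does not. The Cauchy--Schwarz inequality gives \eqref{conj} only up to the factor $(\E V_T^2)^{1/2}/\E V_T$. Our main theorem settles the conjecture in all but finitely many dimensions.

\begin{theorem}\label{main}
There is $d_0$ such that \eqref{conj} holds for all convex bodies $K$ of dimension $d\ge d_0$, with equality only for simplices. Equivalently, for $d\ge d_0$, simplices are the only minimizers of the probability that $d+2$ random points are in convex position.
\end{theorem}

We do not compute $d_0$, and the dimensions $3\le d<d_0$ remain open. The proof relies on the preprint \cite{OAI}, through Theorem~\ref{second} and Theorem~\ref{remainder} below.

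As in \cite{Ra,RR}, we fix one vertex of the random simplex. Let $V_{T,x}$ be the volume of the convex hull of $x$ and $d$ independent uniform points of $T$, and let $\E_K$ denote the average over $x\in K$.

\begin{lemma}\label{mink}
$\E V_K\,(\E V_T)^d\le(\E_K\E V_{T,x})^{d+1}$.
\end{lemma}
\begin{proof}
Place $K$ and $T$ in an affine hyperplane of $\R^{d+1}$ missing the origin. Let $Z_K$ be the zonoid with support function $\E_K|\langle\cdot,x\rangle|$. Up to a common factor, the three expectations are $\vol Z_K$, $\vol Z_T$ and the mixed volume $V(Z_K,Z_T,\dots,Z_T)$. The claim is Minkowski's first inequality~\cite{Sch}.
\end{proof}

It therefore suffices to average one fixed function over a suitable affine image of $K$. Section~\ref{prel} collects notation and known results. In Section~\ref{shape} we show that $\E V_{T,x}$ is very nearly a Euclidean norm. In Section~\ref{stab} we prove that symmetric moments of $K$ differ from those of $T$ by an amount that is \emph{linear} in the deficit in Theorem~\ref{second}. This will force any counterexample to be extremely close to a simplex. Section~\ref{local} excludes such counterexamples, and Section~\ref{final} completes the proof. General references are \cite{SW} for integral geometry and \cite{BGVV} for log-concave measures.

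\section{Preliminaries}\label{prel}

Put $n=d+1$ and assume that $n$ is large. All bodies lie in $\mathcal A=\{x\in\R^n:\sum x_j=n\}$, and $T=\mathcal A\cap\R_+^n$. This simplex has centroid $\one=(1,\dots,1)$ and variance $n/(n+1)$ in every direction of $\mathcal A$. We write $|\cdot|$ for the Euclidean norm of vectors, matrices and tensors, and $\|\cdot\|$ for the operator norm. The letters $c,C$ denote positive constants independent of $n$ and $K$. For $x\in\mathcal A$ put
$$H(x)=n\Big(\frac{\E V_{T,x}}{\E V_T}-1\Big),\qquad u(x)=\frac{|x-\one|}{\sqrt n}.$$
Then $\E_TH=0$, and Lemma~\ref{mink} gives
\begin{equation}\label{reduction}
\log(\E V_K/\E V_T)\le\E_KH.
\end{equation}

The \emph{cone vector} of $K$ has density proportional to $e^{-\sum x_j}$ on the cone spanned by $K$; cf.~\cite{Kl18}. It is a uniform point of $K$ multiplied by an independent factor $r$, where $nr$ has the Gamma$(n)$ distribution. The cone vector $E$ of $T$ has independent standard exponential coordinates. Call $K$ \emph{normalized} if it has the centroid and the covariance of $T$. Its cone vector then has mean $\one$, covariance $I$, density $e^{-\delta-\sum x_j}$ and entropy $n+\delta$, where
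$$\delta=\log(\vol K/\vol T)\ge0 .$$
Let $L_1=x-1$, $L_2=\frac12(x^2-4x+2),\dots$ be the orthonormal Laguerre polynomials, and put $\pi_l(x)=n^{-1/2}\sum_jL_l(x_j)$.

A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$, and an event is negligible if its probability is. We write $a\prec b$, or $a=O_\prec(b)$, if for all $\eps,D>0$ and all large $n$ we have $|a|\le n^\eps b+n^{-D}$. For random variables this is required outside a negligible event. One may take expectations in such a relation if $\E|a|^{3/2}\le n^C$. All estimates are uniform in $K$.

\begin{lemma}\label{facts}
\begin{enumerate}
\item[(i)] If $Z$ has a log-concave density $f$ on $[0,\infty)$, then $f(0+)\,\E Z\le1$ and $\E Z^2\le2(\E Z)^2$; see \cite[Section 2.2]{BGVV}.
\item[(ii)] A log-concave vector in $\R^n$ with covariance $\Sigma$ has Poincar\'e constant at most $C\|\Sigma\|\log n$ \cite{Kl23}. For the uniform distribution on $T$ it is at most $C$ \cite{BW}. Lipschitz functions are exponentially concentrated on the corresponding scale.
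\item[(iii)] The laws of two isotropic log-concave vectors $X,X'$ in $\R^n$ have total variation distance at most $C(n\,\E|X-X'|)^{1/2}$ \cite{MM}.
\end{enumerate}
\end{lemma}

Let $z$ be a standard Gaussian vector in $\R^n$. Put $\partial_j^*=z_j-\partial_j$, and $\partial^*v=\sum_j\partial_j^*v_j$ for a vector field $v$. By Meyer's inequality~\cite[Section 1.5]{Nu},
\begin{equation}\label{meyer}
\|\partial^*v\|_{L^p}\le C_p\big(\|v\|_{L^p}+\|\nabla v\|_{L^p}\big),\qquad1<p<\infty .
\end{equation}
The function $t(a)=-\log\PP(z_1>a)$ maps a Gaussian variable to an exponential one. Put
$$q=t',\qquad\rho(a)=q(a)-a,\qquad k=t/q,\qquad b=k'.$$
Then $q'=q\rho$, $b=1-k\rho$ and $b'=k-q+ab$. Moreover $0<q'<1$ and $q''>0$ \cite{Sa}, and $0<b<\frac12$ and $b'>0$ \cite[Section 2.1]{OAI}. Scalar functions act on symmetric matrices by spectral calculus. Square brackets denote divided differences.

\begin{theorem}[{\cite[Section 2 and the first theorem of Section 3]{OAI}}]\label{remainder}
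Let a random vector in $\R^n$ have covariance $I$ and entropy $n+\delta$. Suppose that the negative logarithm of its density is smooth, with Hessian between two positive multiples of $I$. Then it has an affine image $Y$ with mean $\one$ and the following properties. Write $Y=\nabla\phi(z)$ with $\phi$ convex, and put $J=\nabla^2\phi$ and $A=q^{-1}(J)$. Then $J$ is smooth, $J$ and $J^{-1}$ are bounded, $\E|\nabla J|^2<\infty$, and $\E A=0$. If $A_r=\E z_rA$, and $\lambda_i$ are the eigenvalues of $B=\sum_rA_r^2$, then
$$\E\Big|A-\sum_rz_rA_r\Big|^2+\sum_i\frac{(\lambda_i-1)^2}{(1+\lambda_i)^{3/2}}\le C\delta .$$
\end{theorem}

We also need the energy estimate of \cite[Section 2.4]{OAI} with an additional weight $\xi$. For $M=1$, the last step of the proof is in \cite{KM}.

\begin{lemma}\label{energy}
Let $M\ge0$ be continuous and nondecreasing on $\R$. Define $f,\psi,\Phi$ by $(qf)(a)=\int_{-\infty}^aMq'$, $\psi'=\rho\sqrt M$ and $\Phi'=fq'$. If $\xi\ge0$ is bounded and has a bounded continuous gradient, then
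$$\E\,\xi(Y)\tr f(A)\ge\E\,\xi(Y)|\nabla\psi(A)|^2+\E\big\langle(\nabla\xi)(Y),\nabla\tr\Phi(A)\big\rangle .$$
\end{lemma}
\begin{proof}
Let $e^{-W}$ be the density of $Y$. Let $\mathcal L$ be the operator with $\E v\mathcal Lv'=-\E\langle\nabla v,J^{-1}\nabla v'\rangle$. By \cite[Section 2.3]{OAI},
$$\mathcal LJ_{ij}=-\delta_{ij}+(J\,\nabla^2W\,J)_{ij}+\tr(J^{-1}\partial_iJ\,J^{-1}\partial_jJ).$$
Write $f=F\circ q$. Multiply by $\xi(Y)F(J)_{ij}$, sum, and integrate by parts, as the bounds on $J$ permit. Drop the nonnegative term containing $W$. Since $\nabla(\xi(Y))=J(\nabla\xi)(Y)$, differentiating the weight produces the last term of the claim. In an eigenbasis of $J$, with eigenvalues $\mu_i$, the remaining integrand is $\xi(Y)$ times
$$\sum_{i,j,r}\phi_{ijr}^2\Big(\frac{F(\mu_i)}{\mu_j\mu_r}+\frac{F[\mu_i,\mu_j]}{\mu_r}\Big)=\sum_{i,j,r}\frac{\phi_{ijr}^2}{\mu_i\mu_j\mu_r}\,\frac{\mu_i+\mu_j}2\,M_{ij}.$$
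Here $M_{ij}$ is the mean of $M\circ q^{-1}$ between $\mu_i$ and $\mu_j$. Since $\phi_{ijr}$ is symmetric and $M$ is monotone, the rearrangement inequality shows that replacing $(\mu_i+\mu_j)/2$ by $\mu_r$ does not increase the sum. Finally, $M_{ij}/(\mu_i\mu_j)\ge(\psi\circ q^{-1})[\mu_i,\mu_j]^2$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Random simplices in a simplex}\label{shape}

Put $\gamma=n(1-\E_Tu)$. It is bounded, because $\E_Tu^2=(n-1)/(n+1)$ and $\Var_Tu\le C/n$.

\begin{theorem}\label{thmH}
(i) Uniformly in $x\in\mathcal A$,
$$H(x)-n(u-1)-\gamma\prec\begin{cases}|u-1|+n^{-1/4}\|x\|_\infty^2&\text{if }\frac12\le u\le2,\\ \sqrt n\,(1+u)&\text{always.}\end{cases}$$
(ii) For every $D$ there are $M$ and polynomials $\Xi=\Xi_n$ in $M$ variables, of degree at most $M$ and with coefficients $\prec n^{-1/4}$, with the following property. If $x\in\R^n$ satisfies $\|x\|_\infty\prec1$ and $\pi_1,\dots,\pi_M\prec1$, then with $r=\frac1n\sum x_j$,
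$$r\big(H(x/r)+n\big)=n+\gamma+\sqrt n(\pi_1+\pi_2)-\pi_1^2-\pi_1\pi_2-\tfrac12\pi_2^2+\Xi(\pi_1,\dots,\pi_M)+O(n^{-D}).$$
\end{theorem}

\begin{proof}
Let $\Delta$ be the $(d-1)$-volume of the convex hull of $d$ random points of $T$. Write their affine hull as $\{x\in\mathcal A:s+\langle\theta,x\rangle=0\}$, where $\theta$ is a unit vector in $\one^\perp$ with a random sign. Let $\nu$ be the law of $(\theta,s)$ weighted by $\Delta/\E\Delta$, and let $\sigma$ be the uniform probability measure on the unit sphere of $\one^\perp$. We use the following lemma, whose proof comes afterwards.

\begin{lemma}\label{hyper}
There is a set $\Omega$ with $\nu(\Omega^c)$ negligible on which $s\prec n^{-1/2}$ and $d\nu\le n^C\,d\sigma\,ds$.
\end{lemma}

Write $x=\one+\sqrt n\,u\hat x$ with $|\hat x|=1$. Put $f=|s+\sqrt n\,u\langle\theta,\hat x\rangle|$, and let $\bar f$ be its average over all permutations $\varpi$ of the coordinates of $\hat x$. By symmetry, $H(x)+n$ is a constant multiple of $\int\bar f\,d\nu$. Since $\E_\varpi\langle v,\varpi\hat x\rangle^2=|v|^2/d$ for $v\perp\one$, the function $\bar f$ is $2u$-Lipschitz in $\theta$. Put $c_0(s,u)=\int f\,d\sigma$. Concentration on the sphere and Lemma~\ref{hyper} give
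\begin{equation}\label{crude}
\int\bar f\,d\nu-\int_\Omega c_0(s,u)\,d\nu\prec n^{-1/2}(1+u).
\end{equation}

We claim that for $\frac12\le u\le2$ the right side can be replaced by $n^{-5/4}\|x\|_\infty^2$. We may assume $\|x\|_\infty\le n^{2/5}$. Expand $f=\sum_kc_k(s,u)Z_k(\langle\theta,\hat x\rangle)$ in orthonormal Gegenbauer polynomials, and let $\bar f_k$ be the corresponding terms of $\bar f$. On $\Omega$ we have $\sum c_k^2\le C$. Also $|c_3|\le|s|$, since the odd part of $f$ is bounded by $|s|$. With $P_k=Z_k/Z_k(1)$,
$$\|\bar f_k\|_{L^2(\sigma)}^2=c_k^2\,\E_\varpi P_k(\langle\varpi\hat x,\hat x\rangle).$$
Laplace's integral representation gives $|P_k(t)|\le C_m(|t|^m+n^{-m/2})$ for all $k\ge m$. Bernstein's inequality for random permutations \cite[Chapter 4]{BDR} bounds the $L^m$-norm of $\langle\varpi\hat x,\hat x\rangle$ by $C_m\beta$, where $\beta=n^{-1/2}+\|x\|_\infty^2/n\le2n^{-1/5}$. Hence
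\begin{equation}\label{tail}
\Big\|\sum_{k\ge m}\bar f_k\Big\|_{L^2(\sigma)}\le C_m\beta^{m/2}.
\end{equation}
For $m=5$ this is at most $Cn^{-5/4}\|x\|_\infty^2$.

There is no permutation invariant harmonic of degree $1$ or $2$. For $k=3,4$ the invariant harmonics are the multiples of $\sum_jZ_k(\langle\cdot,v_j\rangle)$, where $v_j$ are the unit vectors pointing to the vertices of $T$. This function has squared norm $n+n(n-1)P_k(-1/d)\ge n/2$. Therefore
$$\|\bar f_k\|_{L^2(\sigma)}\le C|c_k|n^{-1/2}\sum_j|P_k(\langle\hat x,v_j\rangle)|\le C|c_k|n^{-1/2}\|\hat x\|_\infty^{k-2}\prec n^{-3/2}\|x\|_\infty^2 .$$
All $L^p(\sigma)$-norms of harmonics of fixed degree are equivalent, uniformly in $n$. By Lemma~\ref{hyper} and H\"older's inequality with large $p$, we obtain $\int_\Omega|\bar f_k|\,d\nu\prec n^{-5/4}\|x\|_\infty^2$ for each fixed $k\ge1$. By \eqref{tail}, the terms with $k\ge m$ together contribute $O(n^{-D})$ if $m=m(D)$ is large. This proves the claim.

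Let $\kappa=c_0(0,1)$, which is of order one. We have $|c_0-\kappa u|\le|s|$. For $\frac12\le u\le2$, the difference $c_0-\kappa u$ and its derivative in $u$ are $O(s^2)$. Thus $H+n=\alpha(nu+\gamma'+\text{error})$, with constants $\alpha$ and $\gamma'\prec1$ and an error as in (i). The identity $\E_TH=0$ gives $\alpha=1+O_\prec(1/n)$, and (i) follows on subtracting the mean.

For (ii), keep the terms with $k<m$. Their integral over $\Omega$ is a polynomial in the power sums $\sum_j\hat x_j^l$, $l<m$, with coefficients that are smooth in $u$ near $1$. The $i$-th derivatives of these coefficients are $O_i(n^{C_m})$, because the density of $\sqrt n\langle\theta,\hat x\rangle$ has bounded derivatives of every order on $[-1,1]$. Now $r$, and the values of $u$ and $n^{l/2-1}\sum\hat x_j^l$ at $x/r$, are fixed analytic functions of $n^{-1/2}(\pi_1,\dots,\pi_m)$ near $0$. A Taylor expansion of high order gives the asserted formula for some polynomial $\Xi$.

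It remains to bound its coefficients. Since
$$n\,r\,u(x/r)=n\big(1+2n^{-1/2}(\pi_1+\pi_2)-\pi_1^2/n\big)^{1/2},$$
part (i) shows that $\Xi(\pi(E))\prec n^{-1/4}$. The vector $(\pi_1,\dots,\pi_M)(E)$ converges in law to a standard Gaussian vector, at which a nonzero polynomial almost surely does not vanish. By compactness, the coefficients of $\Xi$ are $\prec n^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{hyper}]
Let $g(\theta,s)\vol T$ be the volume of the section of $T$ by the hyperplane. Let $\Sigma$ be the covariance matrix of the section. A random simplex in the section has mean squared volume $d\det\Sigma/(d-1)!$. By the Blaschke--Petkantschin formula \cite[Theorem 7.2.7]{SW}, $\nu$ has density $d\,\omega_d\,g^d\det\Sigma/(2\E\Delta)$, where $\omega_d$ is the area of the unit sphere. Theorem~\ref{second} and Stirling's formula give $\det\Sigma\le n^Cg^2$.

By Lemma~\ref{facts}(ii), the mean distance of a random point of $T$ from a flat of codimension $k$ is at least $\max\{c,kn/(n+1)-C\}^{1/2}$. Hence $\E\Delta\ge n^{-C}/\sqrt{d!}$, and
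\begin{equation}\label{dens}
d\nu\le n^C(\sqrt{2\pi}\,g)^{d+2}\,d\sigma\,ds .
\end{equation}
As a function of $s$, $g$ is a centered log-concave density with variance $n/(n+1)$. So $g\le\min\{1.1,Ce^{-c|s|}\}$, and we may assume $|s|\le C$.

Put $a=\theta+s\one/n$. The density of $\langle a,E\rangle$ at $0$ is $gn/(n-1)$, so that
\begin{equation}\label{fourier}
g\le\frac1{2\pi}\int_\R\prod_j(1-ita_j)^{-1}\,dt .
\end{equation}
Write $p_l(v)=\sum v_j^l$. For a unit vector $v$, Jensen's inequality gives
\begin{equation}\label{jensen}
\prod_j(1+t^2v_j^2)^{-1/2}\le(1+t^2p_4(v))^{-1/(2p_4(v))}.
\end{equation}

Fix a small $c_1>0$ and suppose first that $\|\theta\|_\infty>c_1$. Let $\tau^2$ be the sum of those $\theta_j^2$ that are at most $n^{-1/4}$. At most $n^{1/4}$ indices are omitted, so a union bound gives $\sigma(\tau\le t)\le e^{o(n)}t^n$ uniformly for $\frac1{10}\le t\le1$. If $\tau\ge\frac1{10}$, apply \eqref{jensen} to the small coordinates and keep in \eqref{fourier} also the factor of the largest one. This gives $\sqrt{2\pi}\,g\le(1-c)/\tau$. If $\tau<\frac1{10}$, use $g\le1.1$. By \eqref{dens}, the set $\{\|\theta\|_\infty>c_1\}$ has $\nu$-measure at most $e^{-cn}$.

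If $\|\theta\|_\infty\le c_1$, then \eqref{jensen} gives $\sqrt{2\pi}\,g\le1+Cp_4(\theta)$, so the density is at most $n^Ce^{Cnp_4(\theta)}$. For small $c_1$, the function $e^{Cnp_4}$ has bounded $L^2(\sigma)$-norm on this set. To see this, generate $\theta$ by projecting and normalizing $z$, and use $\E[e^{Cz_1^4/n};\,|z_1|\le3c_1\sqrt n]\le1+C'/n$. We may therefore discard $\sigma$-negligible sets and assume $p_4(\theta)\le C/n$ and $p_3(\theta)\prec1/n$. The density is now at most $n^C$. Expanding the logarithm of the integrand of \eqref{fourier} to fourth order for $|t|\le\log n$, and using \eqref{jensen} elsewhere, gives $\sqrt{2\pi}\,g\le e^{-s^2/2}+O_\prec(1/n)$. By \eqref{dens}, $s\prec n^{-1/2}$.
\end{proof}

\section{Convex bodies with a small deficit}\label{stab}

\begin{theorem}\label{thmstab}
Let $K$ be normalized, with $\delta$ bounded by a constant. After a rotation of $K$ about $\one$, its cone vector $X$ and the functional $\Lambda(f)=\E f(X)-\E f(E)$ satisfy:
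\begin{enumerate}
\item[(i)] $\E|X-E|^2\prec\delta$ for some coupling;
\item[(ii)] $\Lambda(\Xi(\pi_1,\pi_2,\dots))\prec\delta$ for every fixed polynomial $\Xi$;
\item[(iii)] $\Lambda(\pi_2^2)\ge-O_\prec(n^{-1/2}\delta)$.
\end{enumerate}
\end{theorem}

We first regularize $X$. Convolve its density with a narrow Gaussian, multiply by a wide Gaussian, and restore the mean and the covariance by an affine map. The new densities converge almost everywhere and are dominated by a function with exponential decay. So we may assume that $X$ satisfies the hypotheses of Theorem~\ref{remainder}, that its moments of fixed degree have changed negligibly, and that its density $e^{-W_0}$ satisfies
\begin{equation}\label{affine}
\E\big|W_0(X)-\delta-\textstyle\sum X_j\big|\le e^{-n}.
\end{equation}
Let $Y,J,A$ be as in Theorem~\ref{remainder}, and let $e^{-W}$ be the density of $Y$.

\subsection{The choice of coordinates}

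The next lemma is a quantitative form of the equality case in \cite{OAI}.

\begin{lemma}\label{frame}
In suitable orthonormal coordinates, $R=A-\diag(z)$ satisfies $\E|R|^2\prec\delta$.
\end{lemma}

\begin{proof}
Put $A'=\sum z_rA_r$. Theorem~\ref{remainder} gives $\|B\|\le C$ and $|B-I|^2+\E|A-A'|^2\le C\delta$. Since $q$ is $1$-Lipschitz, also $\E|J-q(A')|^2\le C\delta$.

\emph{Step 1: the $A_r$ almost commute.} Let $\mathsf A_{rij}=(A_r)_{ij}$, and put $\mathsf S_{rij}=\mathsf A_{rij}+\mathsf A_{irj}$ and $\mathsf N_{rij}=\mathsf A_{rij}-\mathsf A_{irj}$. Let $a_1,a_2,a_3$ be the commuting operators by which $A'$ acts on the three indices. Put
$$\mathsf D=(a_1-a_2)\mathsf S,\qquad\mathcal N=|\mathsf N|^2+\E|\mathsf D|^2 .$$
We have $\nabla q(A')=q[a_2,a_3]\mathsf A$. Its part antisymmetric in the first two indices is $\frac12\alpha(\mathsf N-\beta\mathsf D)$, where
$$\alpha=\tfrac12(q[a_1,a_3]+q[a_2,a_3]),\qquad\beta=q[a_1,a_2,a_3]/(2\alpha)$$
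are smooth positive functions. Let $0\le\chi\le1$ be a smooth symmetric function of $(a_1,a_2,a_3)$ with compact support, equal to $1$ on $[-L,L]^3$. Put $\mathsf V=\chi\alpha^{-1}(\mathsf N-\beta\mathsf D)$.

Duhamel's formula gives $\sum_r|(\partial_re^{isa_l})v|^2\le s^2\|B\||v|^2$. Since $\mathsf D$ is linear in $z$, we have $\E|\nabla\mathsf D|^2=\E|\mathsf D|^2$. By Fourier inversion, $\E|\mathsf V|^2+\E|\nabla\mathsf V|^2\le C_L\mathcal N$. The symmetric tensor $\nabla J$ is orthogonal to $\mathsf V$. Hence \eqref{meyer} yields
\begin{equation}\label{curl}
\E\langle\chi(\mathsf N-\beta\mathsf D),\mathsf N-\beta\mathsf D\rangle=2\,\E\langle\nabla(q(A')-J),\mathsf V\rangle\le C_L\sqrt{\delta\mathcal N}.
\end{equation}
Wick's formula gives $\E|a_l\mathsf N|^2+\E|a_l\mathsf D|^2\le3\|B\|\mathcal N$. So at least half of $\mathcal N$ has its spectrum in a fixed cube, on which $\beta$ and $1/\beta$ are bounded below. Using $\E\langle\mathsf N,\mathsf D\rangle=0$, we get for large $L$
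$$\E\langle\tfrac\chi\beta(\mathsf N-\beta\mathsf D),\mathsf N-\beta\mathsf D\rangle=\E\langle\tfrac\chi\beta\mathsf N,\mathsf N\rangle+\E\langle\chi\beta\mathsf D,\mathsf D\rangle+2\E\langle(1-\chi)\mathsf N,\mathsf D\rangle\ge(c-C/L)\mathcal N .$$
Fixing a large $L$ and comparing with \eqref{curl} gives $\mathcal N\le C\delta$.

For a symmetric $3$-tensor $\mathsf Z$, write $Z_v=\mathsf Z(v,\cdot,\cdot)$, $Z_r=Z_{e_r}$, $B_{\mathsf Z}=\sum Z_r^2$ and $\mathsf C_{srij}=(Z_rZ_i-Z_iZ_r)_{sj}$. Symmetrize $\mathsf A$, and apply to each index of the result $\mathsf Z_0$ the matrix $\min\{B_{\mathsf Z_0}^{-1/2},I\}$. We obtain a symmetric $\mathsf Z$ with
$$|\mathsf Z-\mathsf A|^2\le C\delta,\qquad B_{\mathsf Z}\le I,\qquad\eta:=|I-B_{\mathsf Z}|^2+|\mathsf C|^2\le C\delta .$$
Indeed, all these $3$-tensors have bounded norm as operators from one index to the other two, and $\nabla\mathsf D$ becomes $2\mathsf C$ when $\mathsf A$ is replaced by $\mathsf Z$.

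\emph{Step 2: eigenvectors of $\mathsf Z$.} Let $\mathcal S$ be the set of unit vectors $v$ with $Z_vv=\lambda_vv$ and $\lambda_v\ge0.99$. Write $Z_v=\lambda_vvv^{\mathsf T}+F_v$. Then $F_vv=0$ and $|F_v|^2=\langle B_{\mathsf Z}v,v\rangle-\lambda_v^2\le0.02$. Since $\mathsf C(v,v,\cdot,\cdot)=\lambda_vF_v-F_v^2$, we have $|F_v|\le2|\mathsf C(v,v,\cdot,\cdot)|$.

For distinct $v,w\in\mathcal S$ and $s=\langle v,w\rangle$, symmetry gives
$$\lambda_ws-\lambda_vs^2=\langle F_vw,w\rangle,\qquad|\langle F_vw,w\rangle|\le|F_v|(1-s^2).$$
Ordering the pair so that $\lambda_w\ge\lambda_v$ shows that $s<\frac12$. Hence $|s|\le3|\langle F_vw,w\rangle|$ in either order, and $\mathcal S$ is finite. Put $\kappa=\max_v\sum_{w\ne v}\langle v,w\rangle^2$. The Gram matrix of the tensors $w\otimes w$ has norm at most $1+\kappa$, so
$$\sum_{w\ne v}\langle v,w\rangle^2\le9(1+\kappa)|F_v|^2 .$$
Thus $\kappa\le1$. It follows that $\sum_v|F_v|^2$, $\sum_{v\ne w}\langle v,w\rangle^2$ and $\sum_v(1-\lambda_v)^2$ are all at most $C\eta$.

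If $\mathcal S$ has more than $n$ elements, keep only $n$ of them. The polar decomposition gives orthonormal vectors $e_v$, whose span contains the $v$, with $\sum|e_v-v|^2\le C\eta$. Let $\mathcal W$ be their orthogonal complement. Then
$$\Big|\mathsf Z-\sum e_v^{\otimes3}-\mathsf Z|_{\mathcal W}\Big|^2\le C\eta .$$
The restriction $\mathsf Z|_{\mathcal W}$ satisfies on $\mathcal W$ the same bounds as $\mathsf Z$, with $C\eta$ in place of $\eta$. Its squared norm is at most $m=\dim\mathcal W$. It remains to prove $m\le\eta\log^9n$.

\emph{Step 3: $\mathcal W$ is small.} Suppose that $m>\eta\log^9n$. Then no element of $\mathcal S$ was discarded. We work with the restricted tensor and put $l=\lceil\log^2n\rceil$. By Wick's formula, $\E\tr Z_z^{2l}$ is a sum of $(2l-1)!!$ terms, one for each pairing of the factors.

Exchanging two adjacent factors changes such a term by $\sum_{r,i}\tr((Z_rZ_i-Z_iZ_r)W_{ri})$, where $W_{ri}$ is the rest of the word, summed over the other indices. The map $x\mapsto\sum W_{ri}x\otimes e_r\otimes e_i$ is composed of copies of the contraction $x\mapsto\sum Z_jx\otimes e_j$ and of its adjoint. Hence $\sum|W_{ri}|^2\le m$, and the change is at most $C\sqrt{m\eta}$. At most $2l^2$ exchanges lead to $\tr B_{\mathsf Z}^l\ge m-Cl\sqrt{m\eta}$. So every term is at least $m/2$, and $\E\|Z_z\|^{2l}\ge\frac12\E z_1^{2l}$.

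For every exponent, each Wick term is also at most $m$. So the median of $\|Z_z\|$ is at most $C\sqrt{\log n}$. Gaussian isoperimetry now shows that the Lipschitz constant of $z\mapsto\|Z_z\|$ is at least $1-o(1)$. A symmetric multilinear form attains its norm on the diagonal. Hence $\mathsf Z(v_0,v_0,v_0)\ge1-o(1)$ for some unit vector $v_0\in\mathcal W$.

For the unrestricted tensor this implies $|Z_{v_0}-v_0v_0^{\mathsf T}|=o(1)$. Therefore $\mathsf Z(v,v,v)\le2^{-1/2}+o(1)$ for unit vectors $v$ at angle $\pi/4$ from $v_0$. The maximum over the enclosed cap is attained in its interior. This gives an element of $\mathcal S$ not orthogonal to $\mathcal W$, a contradiction.
\end{proof}

\subsection{Linearization}

Use the coordinates of Lemma~\ref{frame} for both $z$ and $Y$, and translate $Y$ so that again $\E Y=\one$. Put $E_j=t(z_j)$, $U=Y-E$ and $\Sigma=\Cov Y$. For a scalar function $\varphi$ put $\tilde\varphi=\varphi(A)-\varphi(\diag z)$, and write $\tilde J=\tilde q=\nabla U$. Then $|\tilde J|\le|R|$. By the Gaussian Poincar\'e inequality,
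$$\E|U|^2\prec\delta,\qquad|\Sigma-I|\prec\sqrt\delta .$$
Since $\E A=0$ and $q$ is convex, also $\Sigma\ge(\E J)^2\ge q(0)^2I$.

Lemma~\ref{energy} with $\xi=1$, applied to $M=1$ and to $M=5q^4$, gives $\E|\nabla\log J|^2\le n$ and $\E|\nabla J^2|^2\le\frac45\E|J^2|^2$. The Poincar\'e inequality and $a^4\le C(1+q^4+\log^2q)$ then give $\E|R|^4\le n^C$. This allows us to ignore negligible events below.

The spectral measure of $A$ at $e_j$ has mean $z_j+R_{jj}$, and second moment $|Re_j|^2$ about $z_j$. Hence
\begin{equation}\label{taylor}
|\tilde\varphi_{jj}|\le\|\varphi'\|_\infty|Re_j|,\qquad|\tilde\varphi_{jj}-\varphi'(z_j)R_{jj}|\le\|\varphi''\|_\infty|Re_j|^2 .
\end{equation}
Put $\sigma_j=\rho(z_j)R_{jj}$. We apply \eqref{taylor} to $q$ and to $\log q$, and use the change of variables formula. This gives
\begin{equation}\label{MA}
\tilde J_{jj}=q(z_j)\sigma_j+O(|Re_j|^2),\qquad W(Y)=\sum_j(E_j+\sigma_j)+O(|R|^2).
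\end{equation}

For a polynomial $w$ divisible by $x^2$ and a function $\xi$ on $\R^n$, define
$$G=\sum_j(\partial_j-1)^2\big(w(x_j)\xi\big),$$
$$\cB(w,\xi)=-\E G(Y)+w''(0)\,\E\Big[\xi(Y)\Big(W(Y)-\sum Y_j+1\Big)-\xi(E)\Big].$$
The bilinear form $\cB$ turns out to be the linear part of the inequality in Lemma~\ref{energy}.

\begin{lemma}\label{linear}
Let $w$ be fixed, and let $\xi$ be smooth with $\sup(|\xi|+|\nabla\xi|+|\nabla^2\xi|)\prec1$. Put $\eta=(\nabla\xi)(Y)$. Then
$$\cB(w,\xi)\prec\delta+\E\big[|\partial^*\eta|\min\{|R|^2,\sqrt n\,|R|\}\big]\prec\sqrt n\,\delta .$$
\end{lemma}

\begin{proof}
The second estimate holds because $|\partial^*\eta|\le|z||\eta|+|J||\nabla^2\xi|\prec\sqrt n+|R|$. Write $\approx$ for equality up to $O_\prec$ of the middle expression. For a suitable $\eps$ with $1/\eps\prec1$, we show that each of the four numbers $\cB(x^2\pm\eps w,1\pm\eps\xi)$ is nonnegative up to this error. Their sum is $4\cB(x^2,1)$, and
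$$\cB(x^2,1)=2\delta+\log\det\Sigma-\tr(\Sigma-I)\le2\delta .$$
So each of the four is $\approx0$, and their alternating sum gives the lemma.

Put $L=\log n$. In Lemma~\ref{energy}, the function $f=t^i/q^2$ corresponds to
$$M_i=f+f'/\rho=t^{i-2}(i-1+b)\,k/\rho,\qquad i\ge2 .$$
The number $-\rho'(a)$ is the variance of $z_1$ given $z_1>a$. It is at least $cL^{-2}$ for $a\le L$. Hence $(k/\rho)'\ge cL^{-2}qk/\rho$ there, and differentiation shows
$$0\le M_i\le L^{C_i}M_2,\qquad0\le M_i'\le L^{C_i}M_2'\qquad\text{on }(-\infty,L].$$
We may therefore choose $\eps$ so that $1\pm\eps\xi\ge0$, and so that $x^2\pm\eps w$ gives a nondecreasing $M\ge M_2/2$ on $(-\infty,L]$.

From now on we call these perturbed functions $\xi$ and $w$. Continue $M$ as a constant beyond $L$. Then $f=w(t)/q^2$ on $(-\infty,L]$. The first two derivatives of $f,\psi,\Phi$ are bounded by $L^C$ on $\R$. Here one uses $\rho^2M_2=1-b^2$ and $b'\le C(1+a_+)$; for $a<0$ the latter follows from $|a|b\le k(0)$, by convexity of $k$.

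In the $j$-th terms below, $\xi$ and its derivatives are evaluated at $Y$, the polynomial $w$ at $E_j$, and all other scalar functions at $a=z_j$. Put $m=\psi'^2=\rho^2f+\rho f'$. We have
$$|\nabla\psi(A)|^2\ge\sum_j(\partial_j\psi(A)_{jj})^2\ge\sum_j(m+2\psi'\partial_j\tilde\psi_{jj}).$$
So Lemma~\ref{energy} gives $I_1+I_2+I_3\ge0$, where
\begin{align*}
I_1&=\sum_j\E[\xi(f-m)-\eta_jfq']=\sum_j\E f\rho\,(\tilde J\eta)_j,\\
I_2&=\sum_j\E[\xi\tilde f_{jj}-2\tilde\psi_{jj}\partial_j^*(\xi\psi')]\approx\sum_j\E\big(\xi(f'-2am+m')+2mq\eta_j\big)R_{jj},\\
I_3&=-\E[\partial^*\eta\,\tr\tilde\Phi]\approx-\sum_{j,l}\E\,\eta_l\,\partial_l(f\tilde J_{jj})\\
&\approx\sum_j\E\big[-f'q'\eta_jR_{jj}-(af-f')(\tilde J\eta)_j+fq\,(\tilde J\nabla^2\xi)_{jj}\big].
\end{align*}
For $I_1$ we used $f-m=\partial^*(f\rho)$. For $I_2$ and $I_3$ we used \eqref{taylor}. In the last step we used $\partial_l\tilde J_{jj}=\partial_j\tilde J_{jl}$ and integrated by parts.

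The event $\max z_j>L$ is negligible, so we may now put $f=w/q^2$. From $q'=q\rho$ and $\rho'=q\rho-1$ one computes
$$f\rho-af+f'=\frac{w'-w}q,\qquad f'-2am+m'=\rho(w''-w'),\qquad2mq-f'q'=\rho w' .$$
Therefore
\begin{equation}\label{twosums}
I_1+I_2+I_3\approx\sum_j\E\Big[\frac{w'-w}q(\tilde J\eta)_j+\frac wq(\tilde J\nabla^2\xi)_{jj}\Big]+\sum_j\E\big(\xi(w''-w')+\eta_jw'\big)\sigma_j .
\end{equation}
If $\beta$ is a polynomial with $\beta(0)=0$, then $\beta(t)/q$ grows polynomially and $\partial^*(\beta(t)/q)=(\beta-\beta')(t)$. Taking $\beta=w'-w$ and $\beta=w$ shows that the first sum in \eqref{twosums} equals $-\E G^*$, where
$$G^*=\sum_j\big[(w''-2w'+w)\xi+2(w'-w)\eta_j+w\,\partial_{jj}\xi\big].$$
This is $G(Y)$ with $w$ evaluated at $E_j$ instead of $Y_j$.

In the second sum, split off $w''(0)\E\,\xi\sum\sigma_j$. In the rest, replace $\sigma_j$ by $\partial_jU_j/q$ using \eqref{MA}, and integrate by parts with $\beta=w''-w'-w''(0)$ and $\beta=w'$. The second sum becomes, up to the allowed error,
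$$-\sum_j\E\,U_j\big[(w'''-2w''+w')\xi+2(w''-w')\eta_j+w'\partial_{jj}\xi\big]+w''(0)\,\E\Big[\xi\sum_j(\sigma_j-U_j)+\langle\eta,U\rangle\Big].$$
By Taylor's formula, the first part is $\approx\E G^*-\E G(Y)$, and $\E\langle\eta,U\rangle\approx\E\xi(Y)-\E\xi(E)$. With \eqref{MA} we obtain $I_1+I_2+I_3\approx\cB(w,\xi)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmstab}}

(i) We have $Y=\one+\Sigma^{1/2}O(X-\one)$ for an orthogonal matrix $O$. Put $\ell=\Sigma^{-1/2}O\one$. By \eqref{affine}, $W(Y)$ equals $\langle\ell,Y\rangle$ plus a constant, up to a negligible error. Comparing with \eqref{MA}, we see that $\langle\ell-\one,E\rangle$ is within $O_\prec(\sqrt{n\delta})$ of a constant in $L^1$. Hence $|\ell-\one|\prec\sqrt{n\delta}$, and so $|O\one-\one|\prec\sqrt{n\delta}$.

Thus $O=O_1O_2$, where $O_2$ fixes $\one$ and $O_1$ is a plane rotation through an angle $\prec\sqrt\delta$. Replace $K$ and $X$ by their images under $O_2$. (If $O_2$ reverses orientation, one can finally exchange two coordinates, which does not affect the assertions.) With $y=X-\one$ we now have
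$$Y=\one+Py,\qquad P=I+N,\qquad|N|\prec\sqrt\delta,\qquad\|P^{-1}\|\le C .$$
Since $\E|Y-X|^2=|N|^2$, this proves (i). Moreover, \eqref{affine} gives
\begin{equation}\label{pot}
W(Y)-\sum Y_j=\tr N-\langle\one,Ny\rangle+O_\prec(\delta)\qquad\text{in }L^1 .
\end{equation}

(ii) By (i) and Lemma~\ref{facts}(ii), the coordinates and the $\pi_l$ are bounded by a power of $\log n$ at $X$, $Y$ and $E$, outside a negligible event. Smoothly truncate first the coordinates and then the $\pi_l$ at this level. In this way every fixed polynomial in the $\pi_l$ may be treated as a function satisfying the hypothesis of Lemma~\ref{linear}.

Let $\xi$ be such a polynomial, let $l\ge2$, and put $w(x)=\int_0^\infty L_l(x+s)se^{-s}ds$. Then $w''-2w'+w=L_l$ and $w(0)=w'(0)=0$. Put $G_0=G-w''(0)\xi$. By the chain rule,
\begin{equation}\label{induct}
n^{-1/2}G_0=\pi_l\,\xi+\xi_1,
\end{equation}
where $\xi_1$ is a polynomial in $\pi_1,\pi_2,\dots$ with bounded coefficients and of degree at most that of $\xi$.

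Put $v=N(E-\one)$ and $\zeta=\tr N-\langle\one,v\rangle$. Lemma~\ref{linear}, \eqref{pot} and Taylor's formula give
\begin{equation}\label{moved}
\E G_0(X)+w''(0)\E\xi(E)+\E\big[\langle\nabla G_0(E),v\rangle-w''(0)\xi(E)\zeta\big]\prec\sqrt n\,\delta .
\end{equation}
Integration by parts shows that $G$ is orthogonal to affine functions under the law of $E$. On the facet $x_i=0$ of the orthant, $G_0$ is the sum of the terms of $G$ with $j\ne i$. So it is orthogonal to affine functions on that facet. The divergence theorem therefore has no boundary term, and gives
$$\E\langle\nabla G_0(E),v\rangle=-\E G_0(E)\zeta=w''(0)\E\xi(E)\zeta .$$
Hence \eqref{moved} says $\Lambda(G_0)\prec\sqrt n\,\delta$. The law of $\pi_1$ is the same for all cone vectors, so $\Lambda(\pi_1^i)$ is negligible. Now (ii) follows from \eqref{induct} by induction on the degree.

(iii) Put $\beta=\frac12\E|y|^2y$. By (i), $|\beta-\one|\prec\sqrt{n\delta}$. Define the quadratic function $\xi$ by
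$$\xi(\one+Py)=n^{-1/2}\big(\tfrac12|y|^2-\tfrac n2-\langle\beta,y\rangle\big).$$
Then $\xi(Y)$ is the part of $\pi_2(X)$ orthogonal to affine functions, and $\|\xi(Y)-\pi_2(E)\|_{L^2}\prec\sqrt\delta$. We have $\xi(Y),\xi(E)\prec1$, and Lemma~\ref{linear} applies after a smooth truncation of the values of $\xi$. Outside a negligible event,
$$\eta=(\nabla\xi)(E)+n^{-1/2}(PP^{\mathsf T})^{-1}U .$$
By \eqref{meyer}, $\partial^*$ of the first term is $\prec1$, and $\partial^*$ of the second has $L^2$-norm $\prec\sqrt{\delta/n}$. The first estimate of Lemma~\ref{linear} therefore gives $\cB(x^2,\xi)\prec\delta$.

Up to a negligible error, $W(Y)-\sum Y_j+1$ is affine, and so orthogonal to $\xi(Y)$. We expand the other terms of $\cB(x^2,\xi)$ to first order in $N$. In the first order terms we replace $y$ by $E-\one$ and $\beta$ by $\one$. Using $\E L_2(E_1)(E_1-1)^2=\E(E_1-1)^3=2$, we find, with errors $O_\prec(\sqrt n\,\delta)$,
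\begin{align*}
\sqrt n\,\E\,\xi\sum2L_2(Y_j)&=\sqrt n\,\E\,\xi|Py|^2=2n\E\xi^2+4\tr N,\\
2\sqrt n\sum\E(2Y_j-Y_j^2)\partial_j\xi&=2\sum\E\big(1-(Py)_j^2\big)\big(P^{-\mathsf T}(y-\beta)\big)_j=-2\sum\E y_j^3,\\
\sqrt n\sum\E Y_j^2\partial_{jj}\xi&=\sum\big(1+(PP^{\mathsf T})_{jj}\big)\big((PP^{\mathsf T})^{-1}\big)_{jj}=2n-2\tr N,\\
2\sqrt n\,\E\xi(E)&=|P^{-1}|^2-n=-2\tr N .
\end{align*}
The left sides add up to $-\sqrt n\,\cB(x^2,\xi)$. By (ii), $\sum\E y_j^3=2n+O_\prec(\sqrt n\,\delta)$. Hence
$$\E\pi_2(X)^2\ge\E\xi(Y)^2=1+O_\prec(n^{-1/2}\delta).\qquad\qed$$

\section{Convex bodies close to a simplex}\label{local}

The estimates of Section~\ref{stab} contain additive errors $n^{-D}$. The remaining bodies need a different argument, which works however small $\vol(T\setminus K)$ is.

\begin{theorem}\label{thmlocal}
There is a constant $D$ such that the following holds for large $n$. If $K\subset T$ contains the centroids of the facets of $T$, and $0<\vol(T\setminus K)\le n^{-D}\vol T$, then $\E_KH<\log(\vol K/\vol T)$.
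\end{theorem}

\subsection{Convex subsets of a simplex}

In this subsection $S$ is a simplex with $k\ge2$ vertices and centroid $o$, and $\E$ refers to the uniform distribution on $S$. We use barycentric coordinates $y_j$ with sum $k$. For a function $f$ on $S$, let $f_j$ be its mean on the facet $y_j=0$, and put
$$\cD(f)=\frac{k-1}k\sum_j(f_j-\E f).$$
For Lipschitz $f$ this equals $\E\langle\nabla f,y-o\rangle$. We identify sets with their indicators and put $\mu(x)=\min\{|x|,x^2\}$.

\begin{lemma}\label{sets}
Let $Z\subset S$ be closed and convex. Let $A=S\setminus Z$ have measure $P$, and measure $P_j$ in the $j$-th facet. Then $\cD(A)\ge-C$. If $0<P\le c$, then
$$P\log(1/P)+P\sum_j\mu(P_j/P-1)\le C\,\cD(A).$$
\end{lemma}

\begin{proof}
If $Z$ has no interior, then $\cD(A)\ge-1$. Assume that it has. Condition $k$ independent exponential variables to lie in the cone over a subset of $S$ with measure $p$ and centroid $b$. Superadditivity of relative entropy gives
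\begin{equation}\label{entropy}
\sum_jI(b_j)\le\log(1/p),\qquad I(x)=x-1-\log x .
\end{equation}
Let $b$ and $b'$ be the centroids of $Z$ and $A$. Lemma~\ref{facts}(i) gives $1-P_j\le(1-P)/b_j$. Equivalently,
$$\eps_j:=P_j-P+P(b_j'-1)\ge-(1-P)(b_j-1)^2/b_j .$$
Since $(x-1)^2/x\le e\,(e^{I(x)}-1)$, inequality \eqref{entropy} for $Z$ shows that the negative parts of the $\eps_j$ have sum at most $eP$. Also $\sum\eps_j=\frac k{k-1}\cD(A)$. Hence $\cD(A)\ge-eP$ and $\sum|\eps_j|\le C(|\cD(A)|+P)$. Inequality \eqref{entropy} for $A$ gives $\sum\mu(b_j'-1)\le C\log(1/P)$. It remains to prove $\cD(A)\ge cP\log(1/P)$ for small $P$.

By Gr\"unbaum's inequality, $o\in Z$. Let $P(\lambda)$ be the probability that $o+\lambda(y-o)\in A$. Its left derivative at $1$ is $\cD(A)$. Let $\zeta,\zeta'$ be standard complex Gaussian vectors in $\mathbb C^k$ with correlation $\sqrt\lambda$. Put $x_j=|\zeta_j|^2=ry_j$, with $y\in S$, and $x_j'=|\zeta_j'|^2$. The event
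$$\mathcal E=\{r\ge1,\ o+\lambda(y-o)\in A\}$$
has probability between $cP(\lambda)$ and $P$. On $\mathcal E$, the point $\E[x'\mid\zeta]=\lambda x+(1-\lambda)\one$ lies outside the cone over $Z$. Separate it from this cone by a linear functional. A Gaussian polynomial of degree two is at least its mean with probability at least $c$. So, given $\zeta\in\mathcal E$, the point $x'$ lies in the cone over $A$ with probability at least $c$. Gaussian hypercontractivity gives
$$P(\lambda)\le CP^{2/(1+\sqrt\lambda)}\le CP^{1+(1-\lambda)/4}.$$
Thus $P(\lambda)\le P/4$ for $\lambda=1-C/\log(1/P)$.

By the Brunn--Minkowski inequality, $\Theta(\lambda)=(k-1)\lambda\big(1-(1-P(\lambda))^{1/(k-1)}\big)$ is convex. It lies between $\lambda P(\lambda)$ and $2\lambda P(\lambda)$. Therefore $cP\log(1/P)\le\Theta'(1)\le2P+2\cD(A)$.
\end{proof}

Put $\Gamma(v)=1-(1+v/n)^{-n}$ for $v\ge0$. This function is concave, and satisfies $0\le1-\Gamma'\le2\Gamma$ and $0\le\Gamma-v\Gamma'\le C\Gamma^2$.

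\begin{lemma}\label{functions}
Let $w\ge0$ be convex and Lipschitz on $S$. Put $g=\Gamma(w)$ and $\hat\cD=\cD(g)+C_1\E g^2$, where $C_1$ is a large constant.
\begin{enumerate}
\item[(i)] $|\cD(g)|\le\hat\cD$, and $\E|g-\ell|\le\hat\cD$ for some affine function $\ell$.
\item[(ii)] For $\eps>0$, $\ \int_{\{v\ge0:\,\PP(w>v)\le\eps\}}\cD(\{w>v\})\,\Gamma'(v)\,dv\le\hat\cD+C\sqrt\eps\,\E g$.
\item[(iii)] If $k\le n-2$, then $\Cov(g,\sum y_j^2)\ge-8\,\E g^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\cD(g)=\int_0^\infty\cD(\{w>v\})\Gamma'(v)\,dv$. If $\E g$ exceeds a small constant, (i) and (ii) follow from the first part of Lemma~\ref{sets}, with $\ell=0$.

Otherwise, let $\ell\le w$ be affine with $\ell(o)=w(o)\ge0$. By log-concavity, $\PP(\ell\ge c\|\ell\|_{L^2})\ge c$, so $\|\ell\|_{L^2}\le C\E g$. Convexity gives $\Delta:=\langle\nabla(w-\ell),y-o\rangle\ge w-\ell\ge0$. Now
$$\cD(g)=\E\,\Gamma'(w)\Delta+\E(\Gamma'(w)-1)(\ell-\ell(o))=\E\,\Gamma'(w)\Delta+O(\E g^2).$$
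Together with $|g-\ell|\le Cg^2+\Gamma'(w)\Delta+2g|\ell|$, this proves (i). The integral in (ii) is the expectation of $\Gamma'(w)(\Delta+\ell-\ell(o))$ over an event of probability at most $\eps$. So (ii) follows from the Cauchy--Schwarz inequality.

For (iii), the function $N=(1-g)^{-1/(k+2)}$ is convex. Hence $ry\mapsto e^{-krN(y)}$ is log-concave on the orthant. Lemma~\ref{facts}(i) for its marginals reads
$$\tfrac{k+1}k\,\E[y_j^2N^{-k-2}]\;\E N^{-k}\le2\big(\E y_jN^{-k-1}\big)^2 .$$
By Bessel's inequality, the squares on the right have sum at most $k(\E N^{-k-1})^2+\Var N^{-k-1}$. Also $(\E N^{-k-1})^2\le\E N^{-k}\,\E N^{-k-2}$ and $\E\sum y_j^2=2k^2/(k+1)$. It follows that
$$-\Cov\big(g,\textstyle\sum y_j^2\big)\le2\Var(N^{-k-1})/\E N^{-k}.$$
The variance is at most $\min\{\E g^2,\E N^{-k}\}$, and $\E N^{-k}\le\frac12$ implies $\E g^2\ge\frac14$.
\end{proof}

\subsection{Shrinking simplices}

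Let $K$ be as in Theorem~\ref{thmlocal}, and let $\|\cdot\|_K$ be its gauge with center $\one$. Fix a facet $F$ of $T$, and let $\E$ refer to a uniform point $y\in F$. Put
$$w=n(\|y\|_K-1),\qquad g=\Gamma(w)=1-\|y\|_K^{-n},\qquad p=\E g .$$
Then $p\le Cn^{1-D}$, and we assume $p>0$. The function $w\ge0$ is convex and vanishes at the centroid of $F$. Gr\"unbaum's inequality shows that $K$ contains a ball of radius $c$ about $\one$. So $w$ is $Cn$-Lipschitz.

We uncover the coordinates of $y$ in increasing order, as in R\'enyi's representation of order statistics. At time $s\ge0$ the numbers $\min\{y_j,s\}$ are known. Given these, $y$ is uniform in a regular simplex $S_s$ with $k=k_s$ vertices, where $k_s$ is the number of coordinates above $s$. Let $r=r_s$ be the mean of $y_j-s$ over these coordinates. As $s$ grows, $S_s$ shrinks about its centroid. At rate $(k-1)/r$ it jumps to a uniformly chosen facet. The process ends when $S_s$ is a point, and all integrals over $s$ stop there.

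Let $\E_s,\Cov_s,\cD_s,\hat\cD_s$ refer to $S_s$. The martingale $\E_sf$ has jumps $f_j-\E_sf$, and drift $-\cD_s(f)/r$ between them. If $\Psi$ is bounded and invariant under permutations, its jump does not depend on $j$. Hence, for $0\le s_0\le\infty$,
\begin{equation}\label{cov}
\Cov(g,\Psi)=\E\int_0^{s_0}\kappa_s(\Psi)\,\cD_s(g)\,ds+\E\Cov_{s_0}(g,\Psi),\qquad\kappa_s(\Psi)=\frac{\cD_s(\Psi)}{(k-1)r}.
\end{equation}
Call $s$ \emph{early} if $s\le\frac14$ and $k_s\ge n/2$. At early times $\frac34\le r\le2$. The time $\frac14$ is early with probability at least $1-e^{-cn}$. Put
$$\cG=\E\int_{\text{early}}\hat\cD_s\,ds,\qquad\theta=\min\{\tfrac18\log(1/p),\sqrt n\}.$$

\begin{lemma}\label{gain}
If $D$ is large, then
\begin{enumerate}
\item[(i)] $|\Cov(g,\Psi)|\le C\cG\,\|\Psi\|_\infty$ for every invariant $\Psi$ that vanishes where $k_{1/4}<n/2$;
\item[(ii)] $p\le Cn\,\cG+C\,\E g^2$;
\item[(iii)] $\cG\ge c\,\dfrac\theta{\log n}\,\E g^2-n^{-3}p$.
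\end{enumerate}
\end{lemma}

\begin{proof}
(i) At early times $|\kappa_s(\Psi)|\le3\|\Psi\|_\infty$. On $S_s$, the function $\Psi$ is uncorrelated with affine functions. So Lemma~\ref{functions}(i) gives $|\Cov_s(g,\Psi)|\le2\hat\cD_s\|\Psi\|_\infty$. At other times $s\le\frac14$ both quantities vanish. Now average \eqref{cov} over $0\le s_0\le\frac14$.

(ii) With probability at least $c$ there is no jump before time $1/n$. Then $S_{1/n}$ is $F$ shrunk about its centroid by a factor $\lambda\le1-1/(2n)$. Since $w$ vanishes at the centroid,
$$\cG\ge c\,\E\big(\Gamma(w)-\Gamma(\lambda w)\big)\ge\frac cn\,\E\,w\Gamma'(w)\ge\frac cn\,(p-C\E g^2).$$

(iii) Fix $v\ge v_0=n^{-10}$. Put $A=\{w>v\}$ and $P_s=P_s(v)=\PP(A\mid S_s)$. Then $P_0\le Cp/v_0\le\sqrt p$. Assume $P_0>0$ and put $\QQ=\PP(\,\cdot\mid A)$. Call a jump \emph{big} if it multiplies $P_s$ by more than $n^{33}$. Let $\tau$ be the first time at which
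$$\text{(a) }s=\tfrac14,\quad\text{(b) }P_s\ge e^\theta P_0,\quad\text{(c) }k_s<n/2,\quad\text{or (d) a big jump occurs.}$$
Before $\tau$ we have $P_s\le p^{1/4}$, so Lemma~\ref{sets} applies. Put $G_v=\E\int_0^\tau\cD_s(A)\,ds\ge0$. We claim that
\begin{equation}\label{level}
G_v\ge c\,\frac\theta{\log n}\,P_0\,\big(1-4\,\QQ(\mathrm d)\big).
\end{equation}
We may assume $\QQ(\mathrm d)\le\frac14$. The $\QQ$-probability of (c) without (b) is at most $e^{\theta-cn}\le\frac14$. If $\QQ(\mathrm a)\ge\frac14$, then \eqref{level} follows from $\cD_s(A)\ge cP_s\log(1/p)$.

In the remaining case, (b) occurs without (d) with $\QQ$-probability at least $\frac14$. Let $Z$ be the increment of $\log P_s$ up to time $\tau$, where a big jump is counted as $33\log n$. Since $\QQ(\inf_sP_s\le tP_0)\le t$, we have $\E_\QQ Z\ge\theta/4-1$. Suppose that the jump to the $j$-th facet multiplies $P_s$ by $1+x_j$. Under $\QQ$ it has rate $\frac{k-1}{kr}(1+x_j)$. By Lemma~\ref{sets},
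\begin{align*}
\E_\QQ Z&=\E_\QQ\int_0^\tau\frac{k-1}{kr}\sum_j\big((1+x_j)\min\{\log(1+x_j),33\log n\}-x_j\big)\,ds\\
&\le C\log n\;\E_\QQ\int_0^\tau\sum_j\mu(x_j)\,ds\le C\log n\;G_v/P_0 .
\end{align*}
This proves \eqref{level}.

Big jumps are rare for most $v$. Put $\eta=n^{-30}$. Move the points of a facet towards the opposite vertex by a fraction at most $c\eta n^{-2}$ of the distance. The Lipschitz bound for $w$ shows that $P_{s-}(v)\ge cn^{-32}P_s(v+\eta)$ at every jump. So a jump that is big for the level $v$ satisfies $P_s(v)\le2(P_s(v)-P_s(v+\eta))$. There are at most $n$ jumps, and hence
$$\int_{v_0}^\infty P_0\,\QQ(\mathrm d)\,dv\le2\eta\,\E\sum_{\text{jumps}}P_s(v_0)\le2\eta nP_0(v_0)\le Cn^{-19}p .$$
Now integrate \eqref{level} against $\Gamma'(v)\,dv$ over $v\ge v_0$. By Lemma~\ref{functions}(ii) with $\eps=p^{1/4}$, the left side gives at most $\cG+Cp^{9/8}$. On the right, $\int_{v_0}^\infty P_0\Gamma'\,dv\ge\E(g-v_0)_+\ge\E g^2-v_0p$. This proves (iii).
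\end{proof}

\subsection{Proof of Theorem~\ref{thmlocal}}

We first show that for any constant $C_2$, if $D$ and $n$ are large, then on every facet
\begin{equation}\label{facet}
\Cov(g,H)\ge C_2\,\E g^2 .
\end{equation}
This is trivial if $p=0$. Otherwise put $L=\log^2n$ if $\log(1/p)\ge\log^6n$, and $L=\log^7n$ if not. Define $\tilde u\le u$ by
$$n\tilde u^2=\sum_j\big((y_j-1)^2-(y_j-L)_+^2\big).$$
Consider functions $\Psi=\psi(n\tilde u^2/2)$ with $0\le\psi'\le\alpha$. For these,
$$\cD_s(\Psi)=\E_s\Big[\psi'\sum_{y_j>s}\min\{y_j,L\}\,(y_j-s-r)\Big].$$
The sum is nonnegative by Chebyshev's sum inequality. It is at most $Lkr$, and it vanishes for $s\ge L$. Hence
\begin{equation}\label{slopes}
\kappa_s(\Psi)\ge0,\qquad\int\kappa_s(\Psi)\,ds\le2\alpha L^2 .
\end{equation}

Put $\tilde H=\varphi(\max\{\tilde u,\frac12\})$, where
$$\varphi(u)=n(u-1)+\gamma-n^{-1/5}-\tfrac n2(u-1-n^{-1/3})_+-2n(1-n^{-1/3}-u)_+ .$$
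This is a function of the above type with $\alpha=6$. We have $\tilde H\le H$ on $F$. Indeed, if $\tilde u\le\frac12$, then $\tilde H\le-n$. If $u\ge2$, use the second bound of Theorem~\ref{thmH}(i). Otherwise use the first bound, together with
$$n(u-1)+\gamma-\tilde H\ge n^{-1/5}+\tfrac n2(|u-1|-n^{-1/3})_++\tfrac18(\|y\|_\infty-L)_+^2 .$$
The invariant set
$$\mathcal T=\{\|y\|_\infty\le L,\ |u-1|\le n^{-1/3},\ n/2\le k_{1/4}\le n-2\}$$
has complement of probability at most $e^{-cL}$, and $|H-\tilde H|\le2n^{-1/5}$ on $\mathcal T$. Apply Lemma~\ref{gain}(i) on $\mathcal T$, and use $0\le H-\tilde H\le n^C$ elsewhere. This gives
\begin{equation}\label{replace}
\Cov(g,H)\ge\Cov(g,\tilde H)-Cn^{-1/5}\cG-n^{-3}p .
\end{equation}

\emph{Case $\log(1/p)\ge\log^6n$.} Let $s$ be early. With conditional probability $1-o(1)$, all $y_j$ are at most $L$ and $\sum_{y_j>s}(y_j-s-r)^2=(1+o(1))kr^2$. Then $0.7\le\tilde u\le C$. Hence $\kappa_s(\tilde H)\ge c$. Insert $\cD_s(g)=\hat\cD_s-C_1\E_sg^2$ into \eqref{cov} with $s_0=\infty$. By \eqref{slopes},
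$$\Cov(g,\tilde H)\ge c\,\cG-C\log^4n\;\E g^2 .$$
Here $\theta/\log n\ge\frac18\log^5n$. So \eqref{facet} follows from \eqref{replace} and Lemma~\ref{gain}(ii),(iii).

\emph{Case $\log(1/p)<\log^6n$.} Now $\PP(\mathcal T^c)/p$ is negligible, so we may change polynomially bounded functions outside $\mathcal T$. Put $Q=nu^2/2$. On $\mathcal T$, the derivative of $\tilde H$ with respect to $Q$ is $1/u=1+O(n^{-1/3})$. Hence $\tilde H=(1-n^{-1/4})Q+\Psi$ on $\mathcal T$, with $\Psi$ of the above type and $\alpha=2n^{-1/4}$. By \eqref{cov} and \eqref{slopes}, $\Cov(g,\Psi)\ge-\E g^2$.

For $Q$ we have $\kappa_s(Q)=rk/(k+1)$, which lies in $[\frac12,2]$ at early times. Use \eqref{cov} with $s_0=\frac14$, and Lemma~\ref{functions}(iii) for its last term. Altogether,
$$\Cov(g,\tilde H)\ge c\,\cG-C\,\E g^2-n^{-3}p ,$$
with constants independent of $D$. Since $\theta/\log n\ge(D-2)/8$, inequality \eqref{facet} follows as before if $D$ is large.

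\medskip
Finally put $H_*=H-1$. The integral over $T^n$ of the volume of the spanned simplex is homogeneous of degree $n+1$ in $\vol T$. Moving one facet parallel to itself therefore shows that $H_*$ has mean zero on every facet.

Let $y\in\partial T$, $0\le\lambda\le1$ and $x=\lambda y+(1-\lambda)\one$. The function $\E V_{T,x}$ is an average of absolute values of affine functions of $x$. Hence $\E V_{T,\one}\le\E V_T$ and
$$H_*(x)\ge\lambda H_*(y)-3n(1-\lambda).$$
Integration in polar coordinates over $\|y\|_K^{-1}\le\lambda\le1$ gives
$$\frac1{\vol T}\int_{T\setminus K}H_*\ge\frac1n\sum_F\Big(\frac dn\Cov_F(g,H)-C\,\E_Fg^2\Big).$$
By \eqref{facet} with $C_2$ large, this is positive. Since $\int_TH_*=-\vol T$, we obtain
$$\E_KH<1-\frac{\vol T}{\vol K}\le\log\frac{\vol K}{\vol T}.\qquad\qed$$

\section{Proof of Theorem~\ref{main}}\label{final}

Let $K$ be normalized, and suppose that $\E V_K/\vol K\ge\E V_T/\vol T$. We show that $K$ is a simplex.

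By \eqref{reduction}, $\delta\le\E_KH$, and this remains true after any rotation of $K$ about $\one$. A uniform point of $K$ satisfies $\E u\le1$. By Lemma~\ref{facts}(ii) it also satisfies $u-1\prec n^{-1/2}$ and $\|x\|_\infty\prec1$. So Theorem~\ref{thmH}(i) gives $\delta\le\gamma+o(1)\le C$.

We may therefore rotate $K$ as in Theorem~\ref{thmstab}. The radial factor of a cone vector has mean one, so $\E_KH=\Lambda\big(r(H(x/r)+n)\big)$. Theorem~\ref{thmH}(ii) applies at $X$ and $E$ outside a negligible event. The expectations of $\pi_1,\pi_2,\pi_1^2$ and $\pi_1\pi_2$ depend only on the law of $r$ and on the first two moments of $K$. So $\Lambda$ vanishes on these functions. By Theorem~\ref{thmstab}(ii),(iii), for every $D$ and all large $n$,
$$\delta\le\E_KH=-\tfrac12\Lambda(\pi_2^2)+\Lambda(\Xi)+O(n^{-D})\le n^{-1/5}\delta+O(n^{-D}).$$
Thus $\delta$ is negligible. By Theorem~\ref{thmstab}(i) and Lemma~\ref{facts}(iii), so is $\eps=\vol(K\triangle T)/\vol T$.

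Suppose that $K$ contains a point with $x_j=-\eta<0$. For some $0\le t_0\le5\eps$, the section of $K$ at $x_j=t_0$ has volume at least $c\vol T$. By convexity the same holds, with a smaller $c$, for $t_0-\eta/n\le x_j\le t_0$. Hence $\eta\le Cn\eps$. So $K$ lies in a simplex of volume $(1+Cn^2\eps)\vol T$.

Let $T'$ be a simplex of minimal volume containing $K$. Then $\vol(T'\setminus K)/\vol T'$ is negligible, and $K$ contains the centroids of the facets of $T'$ by a theorem of Klee~\cite{Klee}. After an affine map we may assume $T'=T$. If $K\ne T$, Theorem~\ref{thmlocal} and \eqref{reduction} give $\E V_K/\vol K<\E V_T/\vol T$, contrary to our assumption. Hence $K$ is a simplex. \qed

\end{document}
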